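# The three-state Potts model on the square lattice: loop sum rules and exact power laws

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the fundamental entry of the ground state of the dense loop model on a cylinder, by means of inhomogeneities and a recursion in the size. At loop weight $\sqrt3$ this gives three exact sum rules for the critical three-state Potts model. We deduce its critical and near-critical power laws up to multiplicative constants.

## 1. Introduction

The critical exponents of the planar three-state Potts model were predicted around 1980 [2]. Rigorous progress has come through the random-cluster representation. Crossing estimates were proved in Refs. [3,4], and Duminil-Copin and Manolescu [5] reduced the thermodynamic singularities to two critical quantities, the one-arm probability and the mixing rate. More recently, the six-vertex height function was shown to converge to the Gaussian free field [6]. That paper reports values of random-cluster and Potts exponents as consequences, obtained in companion works; see [7] for the four-state model.

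A scaling limit without a rate determines a power law only in the form $R^{-x+o(1)}$, which allows logarithmic corrections. Schramm asked for the removal of the $o(1)$ in percolation, and this was largely achieved on the triangular lattice [8]. To our knowledge, such bounds were not known for the spin or energy correlations of the three-state model. We prove them here, without using any scaling limit.

Consider the critical random-cluster model of cluster weight 3 on $\mathbb Z^2$, and let $\Lambda_R=[-R,R]^2$.

- $\pi_1(R)$ is the probability of an open path from the origin to $\partial\Lambda_R$.
- $\pi_2(R)$ is the probability of such a path together with a dual path from an adjacent dual vertex to $\partial\Lambda_R$.
- The mixing rate $\Delta(R)$ is the difference between the probabilities that a given edge at the origin is open, under wired and free boundary conditions on $\Lambda_R$.

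We write $f\asymp g$ when $f/g$ stays between two positive constants. **Our main result is**
$$\pi_1(R)\asymp R^{-2/15},\qquad \pi_2(R)\asymp R^{-2/5},\qquad \Delta(R)\asymp R^{-4/5}.\tag{1.1}$$
For the Potts model with weight $\exp(\beta\sum\delta_{\sigma_x\sigma_y}+h\sum\delta_{\sigma_x1})$, it follows that at $\beta_c=\log(1+\sqrt3)$
$$\langle\delta_{\sigma_0\sigma_x}\rangle-\tfrac13\asymp|x|^{-4/15},\qquad {\rm Cov}(\delta_e,\delta_{e+x})\asymp|x|^{-8/5},\qquad M(h)\asymp h^{1/14}.\tag{1.2}$$
Here $\delta_e$ indicates equal spins at the ends of the edge $e$, $M$ is the magnetization, the first two relations are at $h=0$, and $h\downarrow0$ in the third. At $h=0$ and for $t=|\beta-\beta_c|\to0$,
$$\xi\asymp t^{-5/6},\qquad\chi\asymp t^{-13/9},\qquad M\asymp t^{1/9},\qquad C\asymp t^{-1/3}.\tag{1.3}$$
The correlation length $\xi$ and susceptibility $\chi$ are taken at $\beta<\beta_c$, the spontaneous magnetization at $\beta>\beta_c$, and the specific heat $C$ on either side.

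Our starting point is Di Francesco's treatment of the O(1) loop models [1]. One attaches a spectral parameter to each column, turns the Yang–Baxter equation into symmetry and recursion relations, solves for one fundamental entry of the ground state, and derives sum rules. This approach has given the half-plane one-arm probability of percolation [9]. At loop weight $\sqrt3$ the ground state is no longer polynomial. The method still applies to the fundamental entry of a Bethe vector with free parameters, and this entry turns out to be enough.

Section 2 treats a general loop weight. Its outcome is an exact ratio $\rho$ between two six-vertex images of the ground state, together with the order of growth of $\rho$. Section 3 specializes to the Potts model, derives the sum rules, and transfers them to the plane with the results of Refs. [3–5]. Appendix A checks the sum rules in the smallest size.

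## 2. The dense loop model on a cylinder

### 2.1. Transfer matrix and basic relations

Let $L=2N$, $0<\lambda<\pi/2$ and $0\le\varphi\le\pi/2$. Set
$$\zeta=e^{i\lambda/2},\quad q=\zeta^2,\quad\kappa=e^{i\varphi},\quad n=2\cos\lambda,\quad\nu=2\cos\varphi .$$
We work on a cylinder with $L$ columns. The *seam* is the vertical line between columns $L$ and 1. Column $k$ carries a parameter $z_k$ and each row a parameter $s$. With $u=s-z_k$, a face is covered by one of two tiles:

- the first joins left to bottom and right to top, with weight $\sin(\lambda-u)$;
- the second joins left to top and right to bottom, with weight $\sin u$.

Contractible loops have weight $n$ and non-contractible loops have weight $\nu$. Outside Sect. 2.2, all $z_k$ are zero.

A *link pattern* is an isotopy class of $N$ disjoint arcs in the lower half-cylinder, pairing the points $1,\dots,L$ of its rim. Each arc runs rightwards from its left end to its right end, possibly across the seam. The *fundamental pattern* $\alpha_0$ has arcs from $L+1-k$ to $k$, for $1\le k\le N$. It is the only pattern without a little arc from $i$ to $i+1$ for some $i<L$.

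The transfer matrices $\mathcal T(s)$ add one row to a pattern, and commute with one another. The nonnegative matrix $\mathcal T(\lambda/2)$ is irreducible, even at $\nu=0$. Indeed, rows with at most one tile of the second kind act as a shift, possibly composed with a Temperley–Lieb generator. They build any pattern out of $N$ little arcs without closing a loop. Conversely, every pattern has a gap covered by no arc. An alternating row whose caps avoid this gap returns $N$ little arcs and closes no non-contractible loop.

For $\nu>0$ the matrix is aperiodic. For $\nu=0$ it has period two, the classes being given by the parity of the uncovered gaps. In all cases there is a unique positive ground state,
$$\mathcal T(s)\Psi=\Lambda(s)\Psi,\qquad\Psi_{\alpha_0}=1 .\tag{2.1}$$
It is shift invariant and analytic in $(\lambda,\varphi)$.

We now orient the loops, following [10]. An arrow is $+$ if it points up or left, and $-$ otherwise. Let $e$ be the matrix $vv^t$, with $v=\zeta|{+-}\rangle+\zeta^{-1}|{-+}\rangle$. A face becomes the operator $\check R(u)=\sin(\lambda-u)+e\sin u$ from (bottom, right) to (left, top). Its nonzero entries are
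$$\pm\pm\to\pm\pm:\ \sin(\lambda-u),\qquad \pm\mp\to\mp\pm:\ \sin u,\qquad\pm\mp\to\pm\mp:\ e^{\pm iu}\sin\lambda .\tag{2.2}$$
Call the last two vertices $c_\pm$. Let $T_\varphi(s)$ be the periodic row operator on states with $N$ minus signs, with a factor $\kappa^{\pm1}$ for an arrow $\pm$ on the seam.

Define $J_\varphi$ on a link pattern by summing over the orientations of its arcs. An arc with $\pm$ at its left end has weight $\zeta^{\pm1}$, or $(\zeta\kappa)^{\pm1}$ if it crosses the seam. These weights record turning and winding, so
$$T_{\pm\varphi}(s)\,J_{\pm\varphi}=J_{\pm\varphi}\,\mathcal T(s).\tag{2.3}$$
The same relation holds for a row with arbitrary tile weights.

The map $J_\varphi$ is invertible for generic complex $\kappa$. To see this, spread the twist evenly around the cylinder and let $\kappa\to\infty$. The orientation with $+$ at all left ends dominates, and it defines a bijection from patterns to arrow states. Hence $T_{\pm\varphi}(s)$ and $\mathcal T(s)$ have the same characteristic polynomial for all values of the parameters. In particular, $\Lambda(\lambda/2)$ is a simple eigenvalue of $T_{\pm\varphi}(\lambda/2)$. We write
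$$\psi^\pm=J_{\pm\varphi}\Psi .$$

The fundamental entry is read off by the linear form $W$ that gives an arrow state the value $\prod(-q)^{-k}$, the product running over its minus positions $k$. This form annihilates $v$ placed at $(i,i+1)$ for $i<L$. It therefore annihilates $J_\varphi\alpha$ unless $\alpha=\alpha_0$, and
$$W(\psi^+)=\prod_{k=1}^N\left(\zeta\kappa(-q)^{-k}+(\zeta\kappa)^{-1}(-q)^{k-L-1}\right)\doteq\prod_{m=1}^N(1-\kappa^2q^{2m}).\tag{2.4}$$
Here $\doteq$ means equality up to a sign and a monomial in $\zeta^{\pm1},\kappa^{\pm1}$.

### 2.2. Intertwining and recursion relations

We now restore the $z_k$. Let $B(s)$ be the row operator with boundary arrows $+$ on the left and $-$ on the right, and let $|0\rangle=|{+\cdots+}\rangle$. For any $0\le N\le L$, put
$$F_{N,L}=W\big(B(s_1)\cdots B(s_N)|0\rangle\big),$$
$$a(s)=\prod_k\sin(\lambda-s+z_k),\qquad d(s)=\prod_k\sin(s-z_k),\qquad f_{ij}=\frac{\sin(\lambda+s_i-s_j)}{\sin(s_j-s_i)} .$$

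The Yang–Baxter equation gives the intertwining relation
$$B(s|\dots z_i,z_{i+1}\dots)\,\check R_i(z_i-z_{i+1})=\check R_i(z_i-z_{i+1})\,B(s|\dots z_{i+1},z_i\dots).$$
Since $\check R_i$ multiplies $W$ and $|0\rangle$ by the same scalar, $F_{N,L}$ is symmetric in the $z_k$.

At $s_N=z_L$, the lower right vertex must be $c_+$. This freezes the bottom row and the last column, whence
$$F_{N,L}\big|_{s_N=z_L}=(-q)^{-L}a(s_N)\prod_{j<N}\sin(\lambda-s_j+s_N)\;F_{N-1,L-1}.\tag{2.5}$$
These relations determine $F_{N,L}$.

**(P1)** *With $\tau=-(-q)^{L-N+1}$,*
$$F_{N,L}=(-q)^{-NL+N(N-1)/2}\sum_{I\subset\{1,\dots,N\}}\tau^{|I|}\prod_{i\notin I}a(s_i)\prod_{j\in I}d(s_j)\prod_{i\notin I,\,j\in I}f_{ij}.\tag{2.6}$$

We argue by induction from $F_{0,L}=1$. The poles on the right cancel by symmetry in the $s_j$. Both sides are thus combinations of $e^{ims_N}$ with $m=-L,-L+2,\dots,L$.

The term $m=-L$ is absent on the left, because every row contains a vertex $c_+$. On the right, as $s_N\to+i\infty$, we have $a/d\to(-q)^L$, $f_{Nj}\to-q^{-1}$ and $f_{iN}\to-q$. For $I\not\ni N$, the leading terms of $I$ and $I\cup\{N\}$ cancel, so $m=-L$ is absent there too.

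It remains to compare the two sides at the $L$ points $s_N=z_k$, and by symmetry at $s_N=z_L$. There only the sets $I\not\ni N$ contribute, and they satisfy (2.5) term by term. This proves (P1). Formulas of this type are known for partial domain wall partition functions [12].

### 2.3. Solution for the ground state

We return to $L=2N$ and $z_k=0$, and recall the algebraic Bethe Ansatz [11]. Suppose that distinct $s_j$ satisfy
$$\kappa^2a(s_j)\prod_{k\ne j}f_{jk}=d(s_j)\prod_{k\neq j}f_{kj}.\tag{2.7}$$
Then $\prod B(s_j)|0\rangle$, if nonzero, is an eigenvector of $T_\varphi(s)$. With $Q(s)=\prod\sin(s-s_j)$, its eigenvalue obeys
$$(-1)^N\Lambda(s)Q(s)=\kappa\,a(s)Q(s+\lambda)+\kappa^{-1}d(s)Q(s-\lambda).\tag{2.8}$$

Under (2.7), the sum in (2.6) becomes
$$\prod_ja(s_j)\sum_I(\tau\kappa^2)^{|I|}\prod_{j\in I,\,i\notin I}f_{ji}.$$
The last sum has no poles and is bounded, so it is independent of the $s_j$. Taking their imaginary parts far apart replaces its inner product by $\prod_{j\in I}(-q)^{2j-N-1}$. Hence
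$$F_{N,2N}\doteq\prod_ja(s_j)\prod_{m=1}^N(1-\kappa^2q^{2m}),\tag{2.9}$$
with the same product as in (2.4).

Put $s_j=\lambda/2+ix_j$, $p(x)=2\arctan(\cot\frac\lambda2\tanh x)$ and $\theta(x)=2\arctan(\cot\lambda\tanh x)$. An *ordered solution* is a real sequence $x_1<\dots<x_N$ with
$$Lp(x_j)-\sum_k\theta(x_j-x_k)-2\varphi=\pi(2j-N-1).\tag{2.10}$$
It solves (2.7), and the numbers $-x_j$ solve (2.7) for $-\varphi$.

**(P2)** *For $0<\varphi\le\pi/2$ there is an ordered solution such that, with $s_j^\pm=\lambda/2\pm ix_j$,*
$$\psi^\pm\doteq\prod_{j=1}^N\frac{B(s_j^\pm)}{a(s_j^\pm)}\,|0\rangle .\tag{2.11}$$
*Moreover (2.8) holds for both $(\pm\varphi,s^\pm)$, with the eigenvalue $\Lambda(s)$ of (2.1).*

We continue from the free fermion point, in the manner of [13]. Join $(\pi/2,0)$ to $(\lambda,\varphi)$ by the path $\lambda_t=\pi/2+t(\lambda-\pi/2)$, $\varphi_t=t^2\varphi$, for $0\le t\le1$.

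*Small $t$.* At $t=0$ we have $\theta=0$, and (2.10) has an explicit nondegenerate solution. Its Bethe vector is a Slater determinant with consecutive momenta, whose entries are nonzero and have a common phase. It is therefore the Perron–Frobenius vector of the six-vertex matrix.

For small $t>0$ the solution persists analytically, and its eigenvalue at $s=\lambda/2$ is still the unique one of largest modulus. This eigenvalue must be $\Lambda(\lambda/2)$, so $\psi^+$ is a multiple of the Bethe vector. Comparing (2.4) with (2.9), whose common product is nonzero for generic $t$, gives (2.11). The same argument applies to $-\varphi$.

*Compactness.* Ordered solutions along the path stay in a compact subset of $\{x_1<\dots<x_N\}$. Two roots cannot merge, since their right-hand sides in (2.10) differ. If exactly $r\geq1$ roots tended to $+\infty$, the sum of their equations would give $\varphi_t=r(\pi-\lambda_t)$, which is impossible. Escape to $-\infty$ is excluded likewise.

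*Continuation.* Write $Q(s)\propto e^{-iNs}\sum_{k=0}^N b_ky^k$, with $y=e^{2i(s-\lambda/2)}$ and $b_0=1$. Equation (2.8) expresses $(\cos\varphi-\cos(\varphi+2k\lambda))b_k$ in terms of $b_0,\dots,b_{k-1}$ and the coefficients of $\Lambda$. This defines the $b_k$ as meromorphic functions of $t\in(0,1]$. They are real and satisfy (2.8) for small $t$, hence for all $t$.

Suppose they come from an ordered solution for all $t<t_*$. By compactness they are regular at $t_*$, where the polynomial has $N$ simple positive roots $e^{-2x_j}$. Such roots persist analytically near $t_*$. They satisfy (2.7) by (2.8), and (2.10) by continuity. Thus the solution reaches $t=1$, and (2.11) follows by analyticity. This proves (P2).

### 2.4. Symmetries

Let $\mathcal C$ be the operator reversing all arrows.

**(P3)** *The two images of the ground state are related by*
$$\psi^-=\mu\,\mathcal C\psi^+,\qquad|\mu|=\rho(\varphi):=\exp\Big(2\sum_jx_j\Big).\tag{2.12}$$

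Both vectors are nonzero. Indeed, their bilinear product $\sum_\epsilon\psi^+_\epsilon\psi^-_\epsilon$ is the positive partition function obtained by gluing $\Psi$ to its mirror image, with loop weights $n$ and $\nu$.

A periodic row contains as many vertices $c_+$ as $c_-$, so $\mathcal CT_\varphi\mathcal C=T_{-\varphi}$. Simplicity of the eigenvalue then gives the proportionality in (2.12).

A row of $B(s)$ has one more $c_+$ than $c_-$. Thus $B(s)=e^{is}\tilde B(s)$, where $\tilde B$ gives both vertices the weight $\sin\lambda$. The left-right reflection exchanges $\tilde B(s)$ and $\tilde B(\lambda-s)$, and $|a(s_j^+)|=|a(s_j^-)|$. The norms of the two vectors (2.11) therefore differ only through $|e^{is_j^\pm}|=e^{\mp x_j}$. This proves (P3). For related results on $J_\varphi$, and on operators whose eigenvalues are products of Bethe roots, see [14].

### 2.5. Large size behavior

**(P4)** *For fixed $\lambda$ and $0<\varphi\le\pi/2$,*
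$$\rho(\varphi)\asymp L^{\,2\lambda\varphi/(\pi(\pi-\lambda))}.\tag{2.13}$$

The proof uses two classical tools, the integral equation for the counting function and the quantum Wronskian [15]. Constants are independent of $L$, and we set $X=\frac\lambda\pi\log L$.

**Counting the roots.** Define
$$Z(x)=Lp(x)-\sum_j\theta(x-x_j)-2\varphi,\qquad H(x)=\pi\sum_j{\rm sgn}(x-x_j),\qquad S=H-Z .$$
With $K=\theta'/2\pi$ we have $Z=Lp-K*H-2\varphi$. The Fourier transforms of $K$ and $p'/2\pi$ are $\sinh((\frac\pi2-b)k)/\sinh\frac{\pi k}2$, with $b=\lambda$ and $b=\lambda/2$ respectively. Inverting $1+K$ gives
$$Z=Z_0-2\varphi(1-g)-G*S,\tag{2.14}$$
where
$$Z_0(x)=L\arctan\sinh\frac{\pi x}\lambda,\qquad Lp=Z_0+K*Z_0,$$
$$\hat G(k)=\frac{\sinh((\pi-2\lambda)k/2)}{2\sinh((\pi-\lambda)k/2)\cosh(\lambda k/2)},\qquad g=\hat G(0)=\frac{\pi-2\lambda}{2(\pi-\lambda)}<\frac12 .$$
The function $\hat G$ is a product of two Fourier transforms of positive functions, so $G\ge0$ and $\|G\|_1=g$.

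The roots cut the line into $N+1$ intervals. At their endpoints $S$ tends to $\pm\pi$, or to $2\varphi\le\pi$ at infinity. On each interval, $S-G*S$ is monotone by (2.14). Hence $\|S\|_\infty\le\pi+2g\|S\|_\infty$. Since $2g<1$, we conclude that
$$\|H-Z_0\|_\infty\le C.\tag{2.15}$$

**The extreme roots.** We have $0\le\pi N-Z_0(x)\le2e^{-\pi(x-X)/\lambda}$. By (2.15), only boundedly many roots exceed $X$.

Suppose that $(y-D,y+D)\subset(X,\infty)$ contains no root and has $r\ge1$ roots to its right. Let $Z^<$ and $H^<$ be defined like $Z$ and $H$, with these $r$ roots omitted. Then
$$Z^<=Z_0+K*(Z_0-H^<)-2\varphi .$$
The function $Z_0-H^<$ is uniformly bounded, and on $(y,\infty)$ it is within $2e^{-\pi D/\lambda}$ of $\pi r$. As $K$ decays exponentially, for $x\ge y+D$ we get
$$Z^<(x)=\pi N+r(\pi-2\lambda)-2\varphi+O(e^{-cD}).$$
On the other hand, summing the last $r$ equations (2.10) gives $\sum_{j>N-r}Z^<(x_j)=\pi r(N-r)$. Thus $r(\pi-\lambda)-\varphi=O(e^{-cD})$, which bounds $D$. The same reasoning applies on the left, so
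$$|x_j|\le X+C\quad\text{for all }j.\tag{2.16}$$

**The sum of the roots.** Let $Q_\pm(s)=\prod\sin(s-s_j^\pm)$ and
$$Y(s)=\kappa\,Q_+(s+\lambda)Q_-(s)-\kappa^{-1}Q_-(s+\lambda)Q_+(s).$$
Eliminating $\Lambda$ between the two equations (2.8) shows that $Y(s)/\sin^Ls$ has period $\lambda$. Its poles lie in $\pi\mathbb Z$, so it has none, and it equals its limit $2i\sin\varphi$ at imaginary infinity. At $s=ix$ this reads
$$P(x)\sin(\varphi-A(x))=\sin\varphi\,\sinh^Lx,\tag{2.17}$$
where
$$A(x)=\frac12\sum_j\big(p(x+x_j)-p(x-x_j)\big),\qquad P(x)=\prod_{j,\pm}\Big|\sin\Big(\frac\lambda2+i(x\pm x_j)\Big)\Big| .$$
The function $A$ is even. Summing (2.10) gives $A(0)=\varphi$, and direct integration gives
$$\int_{\mathbb R}A=2(\pi-\lambda)\sum_jx_j.\tag{2.18}$$
Let $\bar H(x)=-H(-x)$. Then $A=\frac1{4\pi}p'*(\bar H-H)$. By (2.15) and (2.16), $A$ is uniformly bounded and decays exponentially in $|x|-X$.

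It remains to show that $A$ is close to $\varphi$ inside $[-X,X]$. Put $\ell(x)=\log|2\sin(\frac\lambda2+ix)|$ and $\eta=H+\bar H-2Z_0$. Then
$$\log(2^LP)=\frac1\pi\,\ell*Z_0'+\frac1{2\pi}\,\ell'*\eta .$$
The first term equals $L\log|2\sinh x\coth(\pi x/2\lambda)|$. This is the Poisson formula for the strip $|{\rm Im}\,x|<\lambda/2$, in which that function is harmonic with boundary values $L\ell$.

The function $\eta$ is odd, uniformly bounded, and decays exponentially in $|x|-X$. In the second term we may therefore replace $\ell'$ by $\ell'-1$, which is bounded and decays exponentially at $+\infty$. So this term is $O(1+X-x)$ for $0\le x\le X$. On that range, (2.17) yields
$$0\le\sin(\varphi-A(x))\le\exp\Big(-2e^{\pi(X-x)/\lambda}+C(1+X-x)\Big).$$
The right side is below $1/2$ for $x\le X-C'$, and its integral is bounded. By continuity from $A(0)=\varphi$, the quantity $|\varphi-A|$ is at most twice the right side on $[0,X-C']$. Hence $\int A=2\varphi X+O(1)$, and (2.18) proves (P4).

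## 3. The three-state Potts model

### 3.1. Basic relations

From now on $\lambda=\pi/6$ and $n=\sqrt3$. We need only two twists, $\varphi=\pi/6$ with $\nu=n$, and $\varphi=\pi/2$ with $\nu=0$. By (P4),
$$\rho_1:=\rho(\pi/6)\asymp L^{1/15},\qquad\rho_3:=\rho(\pi/2)\asymp L^{1/5}.\tag{3.1}$$

Take a long finite cylinder with $s=\lambda/2$ in every row, and color the corners of its faces like a checkerboard. The black corners form a square lattice with one edge in each face. This edge is *open* if the arcs of the tile do not cross it.

Close each end of the cylinder with little arcs, either around the white corners (a wired end, $\bullet$) or around the black ones (a free end, $\circ$). Giving all loops the weight $\sqrt3$ produces the critical random-cluster measure of cluster weight 3 [10], each wired end counting as a separate vertex. We denote it by $\mathbb P^{\bullet\bullet}$ or $\mathbb P^{\bullet\circ}$, listing the top end first.

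Below, "lim" sends both ends to infinity at fixed $L$. For $\nu=n$, a half-cylinder then produces a multiple of $\Psi$. For $\nu=0$, it produces a multiple of one of the two parts of $\Psi=\Psi^\bullet+\Psi^\circ$, according to its end. In either case the multiple is the same for both kinds of end, since the shift exchanges them.

Let $o$ be the corner where the seam meets the middle line, and color it black. Let $o^*$ be the next corner to its right. Let $\gamma$ be the loop through the point 1, which lies between them.

### 3.2. Sum rules

We claim that for every even $L$,
$$\lim\mathbb P^{\bullet\bullet}(\text{no contractible loop surrounds }o)=\frac1{\rho_1^2},\tag{3.2}$$
$$\lim\mathbb P^{\bullet\bullet}(\gamma\text{ is non-contractible}\mid o\leftrightarrow\text{top})=\frac1{\rho_1\rho_3},\tag{3.3}$$
$$D_L:=\lim\mathbb P^{\bullet\bullet}(e\text{ open}\mid\text{top}\leftrightarrow\text{bottom})-\frac12=\frac{4\tan(\pi/12)}{|\rho_3^2-\rho_3^{-2}|}\;r_L,\tag{3.4}$$
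where, with $\overset*\leftrightarrow$ denoting a dual connection,
$$r_L=\lim\frac{\mathbb P^{\bullet\circ}(o\leftrightarrow\text{top},\ o^*\overset*\leftrightarrow\text{bottom})}{\mathbb P^{\bullet\bullet}(\text{top}\leftrightarrow\text{bottom})}.$$
By translation and reflection, $D_L$ does not depend on the edge $e$. Without the conditioning the limit would be $1/2$, so $D_L\ge0$ by the FKG inequality.

**A general identity.** Glue a ground state of twist $\varphi_1$, reflected into the upper half-cylinder, to one of twist $\varphi_2$ in the lower half. Let $\mathcal G(w)$ be the total weight, where

- contractible loops count $w$ if they surround $o$, and $n$ otherwise;
- non-contractible loops count $2\cos\varphi_1$ if they pass above $o$, and $2\cos\varphi_2$ if they pass below.

Let $(\cdot,\cdot)$ be the standard bilinear form on arrow states, and expand $(\psi_1^\pm,\psi_2^\pm)$ in oriented loops. A clockwise loop around $o$ has weight $qe^{\pm i(\varphi_1+\varphi_2)}$, and its reverse has the inverse weight. The other loops receive the weights just listed. Hence $(\psi_1^\pm,\psi_2^\pm)=\mathcal G(2\cos(\lambda\pm(\varphi_1+\varphi_2)))$. Since $\mathcal C$ preserves the form, (P3) gives
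$$\big|\mathcal G(2\cos(\lambda-\varphi_1-\varphi_2))\big|=\rho(\varphi_1)\rho(\varphi_2)\,\big|\mathcal G(2\cos(\lambda+\varphi_1+\varphi_2))\big|.\tag{3.5}$$

**First sum rule.** For $\varphi_1=\varphi_2=\pi/6$, Eq. (3.5) is $\mathcal G(n)=\rho_1^2\,\mathcal G(0)$. This is (3.2).

**Second sum rule.** For $\varphi_1=\pi/2$ and $\varphi_2=\pi/6$, it is $\mathcal G(0)=\rho_1\rho_3|\mathcal G(-n)|$.

Split the upper state as $\Psi^\bullet+\Psi^\circ$, and shift the second part by one column. Then $\mathcal G(w)$ becomes, up to a normalization independent of $w$, the limit of
$$\mathbb E^{\bullet\bullet}\sum_{c\in\{o,o^*\}}(w/n)^{m(c)}\,\mathbf 1\{\text{no non-contractible loop passes above }c\},$$
where $m(c)$ counts the contractible loops around $c$.

At $w=0$ the sum is $\mathbf 1\{o\leftrightarrow\text{top}\}$, since a white corner is always separated from a wired end.

At $w=-n$, the two terms cancel if $\gamma$ is contractible, because the indicators agree and $|m(o)-m(o^*)|=1$. If $\gamma$ is non-contractible, then $m(o)=m(o^*)=0$, and the sum is again $\mathbf 1\{o\leftrightarrow\text{top}\}$. This proves (3.3).

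**Third sum rule.** Take $\varphi_1=\varphi_2=\pi/2$, and write $T_\pm=T_{\pm\pi/2}(\lambda/2)$ and $\Lambda=\Lambda(\lambda/2)$. Let $\epsilon$ be the diagonal operator giving the sign of the arrow at the point 1.

We first expand $(\psi^\pm,\epsilon\psi^\pm)$. Loops around $o$ acquire the factor $\kappa^{2}=-1$ in either orientation. Configurations without non-contractible loops thus contribute equally for both signs. A non-contractible loop other than $\gamma$ has total weight zero.

If $\gamma$ is non-contractible and points up at the point 1, it has $o$ on its left. It then runs leftwards above $o$ or rightwards below $o$, and in both cases has weight $\mp i$. With the sign $\epsilon$, its two orientations add up to $\mp2i$. Therefore
$$(\psi^+,\epsilon\psi^+)-(\psi^-,\epsilon\psi^-)=-4i\,\mathcal P,$$
where $\mathcal P$ is the weight of the configurations in which $\gamma$ is the only non-contractible loop, counted with weight 1.

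Both $\mathcal P$ and $\mathcal G(n)$ split into two equal parts, according to the color of the top end. It follows that $\mathcal P=r_L\,\mathcal G(n)$. Using (P3) and $\mathcal C\epsilon\mathcal C=-\epsilon$, we obtain
$$(1+\mu^2)(\psi^+,\epsilon\psi^+)=-4i\,r_L\,\mathcal G(n).\tag{3.6}$$

Next insert one more row, in which the second tile of column 1 carries an extra minus sign. Let $O_\pm$ be its two six-vertex versions. The number $\mathcal E=(\psi^\pm,O_\pm\psi^\pm)$ is a loop partition function with $w=-n$ and $\nu=0$, so it is the same for both signs.

In the absence of non-contractible loops, $(-1)^{m(o)}$ is $+1$ for wired ends and $-1$ for free ends. By duality, the marked edge is open with probability $\frac12+D_L$ in the first case and $\frac12-D_L$ in the second. Each case has total weight $\Lambda\mathcal G(n)/2$. Hence
$$|\mathcal E|=2D_L\,\Lambda\,\mathcal G(n).\tag{3.7}$$

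Compared with $T_\pm$, the operator $O_\pm$ multiplies the three kinds of vertices (2.2) in column 1 by $1$, by $-1$, and by $\mp i\tan\frac\lambda2$ for $c_\pm$. Only the last factor changes under arrow reversal. As $c_\pm$ are exactly the vertices that change the vertical arrow,
$$\mathcal CO_-\mathcal C=O_++i\tan\tfrac\lambda2\,(T_+\epsilon-\epsilon T_+).$$
At $s=\lambda/2$ the transpose of $T_+$ is $T_-$, and $T_-=-T_+$ because $\kappa=i$. So $\psi^+$ is a left eigenvector of $T_+$ with eigenvalue $-\Lambda$. Applying (P3) to $\mathcal E=(\psi^-,O_-\psi^-)$ now gives
$$\mathcal E=\mu^2\Big(\mathcal E-2i\Lambda\tan\tfrac\lambda2\,(\psi^+,\epsilon\psi^+)\Big).$$
With (3.6), this becomes
$$(\mu^2-\mu^{-2})\,\mathcal E=8\tan\tfrac\lambda2\;r_L\,\Lambda\,\mathcal G(n).$$
The right side is positive and $\mathcal E$ is real, so $\mu^2=\pm\rho_3^2$. Together with (3.7), this proves (3.4).

### 3.3. Arm probabilities

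We use the FKG inequality, the domain Markov property, the comparison of boundary conditions, and the following known facts about the critical model [3,4].

**(R1) Crossings.** A topological rectangle whose extremal length lies in a fixed compact subset of $(0,\infty)$ is crossed by an open path with probability at least $c$, under any boundary condition. The same holds for dual paths.

**(R2) Mixing.** Changing the configuration or the boundary condition on one side of an annulus of fixed modulus changes the probability of any event on the other side by a bounded factor. The proof needs only open and dual circuits in the annulus, so it also covers a band of height $L$ on our cylinder.

**(R3) Extension of arms.** For $j=1,2$ we have $\pi_j(2R)\asymp\pi_j(R)$. At the cost of a bounded factor, the arms may be required to be well separated and to land on prescribed boundary arcs. They may then be prolonged along disjoint corridors of width comparable to $R$.

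Measure heights from the middle line. Let $U$ be the $\mathbb P^{\bullet\bullet}$-probability that height $2L$ is connected to the top. Uniformly in the length of a long cylinder symmetric about the middle line,
$$\begin{aligned}
\mathbb P^{\bullet\bullet}(\text{no contractible loop surrounds }o)&\asymp\pi_1(L),\\
\mathbb P^{\bullet\bullet}(o\leftrightarrow\text{top})&\asymp\pi_1(L)\,U,\\
\mathbb P^{\bullet\bullet}(o\leftrightarrow\text{top},\ \gamma\text{ non-contractible})&\asymp\pi_2(L)\,U,\\
\mathbb P^{\bullet\circ}(o\leftrightarrow\text{top},\ o^*\overset*\leftrightarrow\text{bottom})&\asymp\pi_2(L)\,U^2,\\
\mathbb P^{\bullet\bullet}(\text{top}\leftrightarrow\text{bottom})&\asymp U^2.
\end{aligned}\tag{3.8}$$

For the upper bounds, each event implies the indicated arms up to distance $cL$, and the indicated connections from heights $\pm2L$ to the ends. By reflection, duality and (R2), each such connection has probability comparable to $U$. The factors decouple by (R2).

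For the lower bounds, (R1) and FKG give, with probability at least $cU$, a non-contractible open circuit between heights $L$ and $2L$ that is connected to the top. Reveal the highest such circuit and everything above it. Where needed, do the same in the lower half with an open or a dual circuit. The remaining region carries a random-cluster measure, in which (R1)–(R3) let us prolong the arms to the circuits, or join the two circuits.

For the first line, it suffices to join $o$ to any non-contractible open circuit. For the third, we also join $o^*$ to a non-contractible dual circuit between heights $-2L$ and $-L$. Then $\gamma$ has a non-contractible circuit on each side, so it is non-contractible. This proves (3.8).

Combining (3.1)–(3.4) with (3.8), we find successively
$$\pi_1(L)\asymp L^{-2/15},\qquad\frac{\pi_2(L)}{\pi_1(L)}\asymp L^{-4/15},\qquad D_L\asymp\pi_2(L)L^{-2/5}\asymp L^{-4/5}.\tag{3.9}$$

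### 3.4. The mixing rate

We now compare $D_L$ with $\Delta$. We need the results of Sects. 3–4 of Ref. [5] on double four-petal flower domains and boosting pairs of boundary conditions, in the following form.

**(R4)** For large $R$, there is an edge-by-edge exploration of $\Lambda_{2R}\setminus\Lambda_R$ that succeeds with probability at least $c$, under any boundary condition. On success, it leaves an inner domain containing $\Lambda_R$ and an outer domain containing the exterior of $\Lambda_{2R}$. Each is bounded by four arcs, called petals, which are alternately open and dual-open and have endpoints at mutual distances at least $cR$. Each inner petal is joined to the corresponding outer petal by a path of its own type. In the inner domain, wiring the two open petals to each other raises the probability that the central edge is open by at least $c\Delta(R)$.

Write $\mathcal A=\{\text{top}\leftrightarrow\text{bottom}\}$, and let $\omega_e$ indicate that $e$ is open. All probabilities below refer to $\mathbb P^{\bullet\bullet}$.

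**Upper bound.** Run the exploration around $e$ with $R=\lfloor L/20\rfloor$. On success, reveal all other edges outside the inner domain.

By FKG, each revealed edge moves the conditional expectations of $\omega_e$ and $\mathbf 1_{\mathcal A}$ in the same direction. Hence ${\rm Cov}(\omega_e,\mathbf 1_{\mathcal A})$ is at least the expectation of their final conditional covariance, which is itself nonnegative.

Let $\mathcal B$ be the event that the exploration succeeds and that, outside the inner domain, one open petal is connected to the top, the other is connected to the bottom, and the two ends are not connected to each other. We have $\mathbb P(\mathcal B)\ge cU^2$. To see this, construct the two circuits of Sect. 3.3, join the open petals to them, and join the dual petals around the cylinder, using (R1).

On $\mathcal B$, the event $\mathcal A$ says that the two open petals are connected within the inner domain. Wiring them together multiplies the weights by $1+2\cdot\mathbf 1_{\mathcal A}$, up to normalization. This raises the mean of $\omega_e$ by at most twice the conditional covariance. By (R4), that covariance is therefore at least $c\Delta(R)$.

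Dividing by $\mathbb P(\mathcal A)\asymp U^2$ and taking the limit gives $D_L\ge c\Delta(R)$. By (3.9),
$$\Delta(R)\le CR^{-4/5}.\tag{3.10}$$

**Lower bound.** Let $V=\sum(\omega_e-\mathbb E\omega_e)$, summed over the $2L^2$ edges between heights $-L$ and $L$. Then $\lim\mathbb E[V\mid\mathcal A]=2L^2D_L$.

The event $\mathcal A$ implies both connections from heights $\pm2L$ to the ends. So (R2) and (3.8) give $\mathbb E[V^2\mid\mathcal A]\le C\,\mathbb E[V^2]$.

If two edges are the centers of disjoint boxes of radius $r$, conditioning outside the boxes bounds their covariance by $\Delta(r)^2$. Hence $\mathbb E[V^2]\le CL^2\sum_{r\le L}r\Delta(r)^2$. The Cauchy–Schwarz inequality now yields
$$\sum_{r\le L}r\Delta(r)^2\ge cL^2D_L^2\ge c'L^{2/5}.$$
By (3.10), the terms with $r\le\varepsilon L$ contribute at most $C(\varepsilon L)^{2/5}$. Since $\Delta$ is nonincreasing, the others contribute at most $L^2\Delta(\lfloor\varepsilon L\rfloor)^2$. Fixing $\varepsilon$ small gives $\Delta(R)\ge cR^{-4/5}$. This completes the proof of (1.1).

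### 3.5. Power laws

Ref. [5] proves the following relations up to constants. At criticality,
$$\mathbb P(0\leftrightarrow x)\asymp\pi_1(|x|)^2,\qquad{\rm Cov}(\omega_e,\omega_{e+x})\asymp\Delta(|x|)^2,\qquad M(h)\asymp\pi_1(R_h),$$
where $R_h^2\,\pi_1(R_h)\asymp1/h$. Near criticality,
$$\xi^2\Delta(\xi)\asymp\frac1t,\qquad\chi\asymp\xi^2\pi_1(\xi)^2,\qquad M\asymp\pi_1(\xi),\qquad C\asymp\sum_{r\le\xi}r\Delta(r)^2 .$$
In the ordered phase, $\xi$ here is the correlation length of finite clusters.

We have used the Edwards–Sokal coupling to name the Potts quantities. Under it, the correlations in (1.2) are constant multiples of $\mathbb P(0\leftrightarrow x)$ and ${\rm Cov}(\omega_e,\omega_{e+x})$. The magnetization is a constant multiple of the probability of a connection to infinity, or to the ghost vertex when $h>0$. Substituting (1.1) gives (1.2) and (1.3).

## 4. Conclusion

The fundamental entry of the loop ground state fixes the relative normalization of its two six-vertex images. For the three-state Potts model, this ratio at two values of the twist determines the magnetic and thermal power laws, and excludes multiplicative logarithmic corrections. We have not shown that the ratios in (1.1)–(1.3) converge.

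Section 2 and the identity (3.5) hold for every $0<\lambda<\pi/2$. What singles out $\lambda=\pi/6$ is that the weights $2\cos\lambda$, $2\cos3\lambda$ and $2\cos5\lambda$ equal $n$, $0$ and $-n$. Each of these has a direct probabilistic meaning. A general cluster weight would require a further relation.

## Appendix A. The case $L=2$

Here $\Psi=(1,1)$, and (2.10) reads $p(x_1)=\varphi$. Thus
$$\rho(\varphi)=\frac{\cos((\lambda-\varphi)/2)}{\cos((\lambda+\varphi)/2)},\qquad\rho_1=\frac2{\sqrt3},\qquad\rho_3=\sqrt3 .$$
Also $r_2=1/\sqrt3$. The right sides of (3.2), (3.3) and (3.4) are $3/4$, $1/2$ and $\sqrt3-3/2$.

The graph is a chain of independent double edges. Each has two, one or no open edges, with weights $3$, $2\sqrt3$ and $3$. The three left sides are therefore
$$1-\Big(\frac12\Big)^2,\qquad\frac12,\qquad\frac{3+\sqrt3}{3+2\sqrt3}-\frac12,$$
in agreement with these values.
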